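\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\sn}{sn}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\ff}{\mathfrak f}
\newcommand{\cB}{\mathcal B}
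\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\tL}{\widetilde L}
\newcommand{\tG}{\widetilde G}
\newcommand{\oU}{\overline U}

\title[Reduction to depth zero for $p$-adic classical groups]{Reduction to depth zero for $p$-adic classical groups and their inner forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be an inner form of a $p$-adic general linear group or, with $p$ odd, of a $p$-adic classical group. Helm, Kurinczuk, Skodlerack and Stevens split the smooth representations of $G$ over a $\ZZ[1/p,\mu_{p^\infty}]$-algebra $R$ into factors indexed by endo-parameters, and conjectured that each factor is equivalent to the depth zero category of a centralizer $G_\beta$. We prove this conjecture, for every such $R$ and with no tameness hypothesis. The equivalence preserves supports in Hecke algebras and, up to a character twist, commutes with parabolic induction and restriction. It follows that every $R$-block of $G$ is equivalent to a block of depth zero, and that families of beta extensions with full intertwining always exist.
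\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{}
Bernstein \cite{Be} determined the blocks of the category of smooth complex representations of a reductive $p$-adic group, and the theory of types \cite{BK} aims to describe each of them by a Hecke algebra. Over a ring such as $\overline{\FF}_\ell$ or $\overline{\ZZ}_\ell$, with $\ell\ne p$, blocks are larger, and both finding and describing them is harder. One expects that both problems can be reduced to representations of depth zero of auxiliary groups; see \cite{DatF}.

\subsection{}
From now on, $G$ is an inner form of a general linear group, or $p$ is odd and $G$ is an inner form of a symplectic, special orthogonal or unitary group. The base field may have any characteristic. Let $R$ be a $\ZZ[1/p,\mu_{p^\infty}]$-algebra. The main theorem of Helm, Kurinczuk, Skodlerack and Stevens \cite{HKSS} is a decomposition
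\[\Rep_R(G)=\prod_{\ft}\Rep_R(\ft)\]
indexed by endo-parameters, which is the block decomposition when $R=\overline{\ZZ}[1/p]$. An endo-parameter $\ft$ is represented by a semisimple character attached to an element $\beta$ of the Lie algebra, with centralizer $G_\beta$. For $R$ a domain, \cite[Conjecture 7.16]{HKSS} predicts that $\Rep_R(\ft)$ is equivalent to the depth zero category $\Rep_R(\mathbf 0_{G_\beta})$. Assuming that a family of beta extensions with full intertwining exists, \cite[Theorem 7.15]{HKSS} gives a bijection between the blocks of these two categories.

The closest earlier results that we know of are the following.
\begin{enumerate}
\item Chinello \cite{Ch} reduced the blocks of $\GL_m(D)$ to depth zero over an algebraically closed field of characteristic $\ne p$.
\item Over $\CC$, individual Bernstein blocks were reduced to depth zero by Heiermann \cite{He} for classical groups, and by Adler, Fintzen, Mishra and Ohara \cite{AFMO} in the tame case.
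\item Dat and Fintzen \cite{DF} obtained a reduction to depth zero over $\overline{\ZZ}[1/p]$ for tame reductive groups. It reaches every block when $p$ does not divide the order of the Weyl group.
\item Without tameness, Skodlerack and Ye \cite{SY} constructed compatible families of beta extensions over a chamber of the building of $G_\beta$. For classical groups their compatibility holds on the subgroups $J^\circ$ attached to connected parahoric subgroups.
\end{enumerate}

\subsection{}
We prove the conjecture in full. Write $L=G_\beta$. To a rational point $x$ of the building of $L$ are attached its stabilizer $L_x$, with pro-$p$ radical $L_x^1$, and a Heisenberg representation $\eta_x$ of a pro-$p$ group $J^1_x$. Put $J_x=L_xJ_x^1$.

\begin{theorem}[Theorems \ref{equiv} and \ref{parabolic}, Corollary \ref{kappa}]\label{main}
For every endo-parameter $\ft$ of $G$ and every $\ZZ[1/p,\mu_{p^\infty}]$-algebra $R$, there is an $R$-linear equivalence of categories
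\[\cF:\Rep_R(\ft)\xrightarrow{\ \sim\ }\Rep_R(\mathbf 0_{G_\beta}).\]
Moreover:
\begin{enumerate}
\item There are extensions $\kappa_x$ of $\eta_x$ to $J_x$ such that $\cF(\ind_{J_x}^G(\kappa_x\otimes\zeta))\simeq\ind_{L_x}^L\zeta$ for every representation $\zeta$ of $L_x/L_x^1$. The resulting isomorphisms of Hecke algebras preserve supports.
\item At vertices the $\kappa_x$ are beta extensions, and they have full intertwining.
\item Up to twisting by a character of the Levi subgroup, $\cF$ commutes with parabolic induction and restriction.
\end{enumerate}
\end{theorem}

Thus the bijection of blocks in \cite{HKSS} holds unconditionally, and corresponding blocks are equivalent. Part (2) settles the conjecture on beta extensions from \cite{HKSS2} recalled in \cite[\S7.5]{HKSS}.

\subsection{}
The proof does not use the inductive construction of semisimple characters, only their intertwining and Iwahori decompositions. After induction to the pro-$p$ radicals of parahoric subgroups of $G$, the $\eta_x$ form a system of modules on the building of $L$. Since the building is contractible, a central extension of $L$ acts on this system. The main step is to split this extension. Over stabilizers of points we do so by prescribing determinants, corrected by a spinor norm. What remains is a commutator, which we compute in a Levi subgroup. The splitting turns a representation of $G$ into a coefficient system for $L$, and so into a representation of depth zero.

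\subsection{}
We do not treat classical groups with $p=2$ or exceptional groups. Nor do we address the expectation in \cite[Remark 7.17]{HKSS} that $G_\beta$ can be replaced by a canonical tamely ramified group.

\subsection*{Structure of the paper}
Section \ref{sec2} contains preliminaries on the building of $L$ and on depth zero. Section \ref{sec3} constructs the central extension and Section \ref{sec4} splits it. The equivalence is proved in Section \ref{sec5}, and compared with parabolic functors in Section \ref{sec6}.

\subsection{History of the ideas in the paper}
Building equivalences from coefficient systems is an idea of Dat \cite{DatE}, and we rely on a theorem of Lanard \cite{La}, due to Wang for $\GL_n$. Signatures of permutations were used to compare beta extensions by Blondel \cite{Bl}, and are combined with determinants in \cite{SY}. The use of spinor norms to extend such signatures is taken from Fintzen, Kaletha and Spice \cite{FKS}, who work in the tame case. Our computations with positive elements follow Bushnell and Kutzko \cite{BK}.

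\section{Preliminaries}\label{sec2}

\subsection{Monomial representations}
Put $\mu=\mu_{p^\infty}\subset\CC$ and $R_0=\ZZ[1/p,\mu]$. The roots of unity in $R_0$ form the group $\pm\mu$. Unless we say otherwise, representations are smooth and have coefficients in $R_0$. A representation of a pro-$p$ group is \emph{monomial} if it is induced from a $\mu$-valued character of an open subgroup. Its rank is then a power of $p$.

\begin{lemma}\label{monomial}
Let $W,W'$ be monomial representations of open pro-$p$ subgroups $K,K'$ of $G$.
\begin{enumerate}
\item The module $\Hom_{K\cap K'}(W,W')$ is free, of rank $\dim\Hom_{K\cap K'}(W\otimes\CC,W'\otimes\CC)$.
\item Suppose $W\otimes\CC$ is irreducible. Then $W$ is projective, and for any representation $X$ of $K$, evaluation identifies $W\otimes\Hom_K(W,X)$ with a direct summand of $X$, its $W$-isotypic part.
\end{enumerate}
\end{lemma}

\begin{proof}
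Mackey's formula reduces (1) to the case of two characters, where it is clear. For (2), pass to a finite quotient of $K$. Its order and the rank of $W$ are units. So the central idempotent $e$ of $W\otimes\CC$ lies in $R_0[K]$, and Fourier inversion gives $eR_0[K]\simeq\End_{R_0}(W)$. Now apply Morita equivalence.
\end{proof}

In particular, if in (2) the module $\Hom_K(W,X)$ is free of rank one, its generators are exactly the split injections. Also, monomial representations with the same irreducible complexification are isomorphic.

\subsection{The building of the centralizer}
We describe $G$ as in \cite[\S2.8]{HKSS}. Thus $V$ is a vector space over a division algebra $D$ with centre $F$, and $\tG=\GL_D(V)$. Either $h=0$ and $G=\tG$, or $p$ is odd, $h$ is a non-degenerate $\varepsilon$-hermitian form relative to $F/F_{\mathsf o}$, and $G$ is its connected isometry group. In the second case, $\Sigma$ is the group of order two acting on $\tG$ through $h$.

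Fix $\ft$ and a semisimple character of endo-parameter $\ft$, attached to $\beta$. Put $E=F[\beta]$ and $L=G_\beta$, and let $B$ be the centralizer of $\beta$ in $\End_D(V)$. The group $L$ is a product of general linear and classical groups over finite extensions of $F_{\mathsf o}$. It is the group of points of a connected reductive group over one local field. (In characteristic $p$, view each field as an unramified extension of $\FF_p(\!(t)\!)$.)

Let $\cB$ be the set of $\mathfrak o_E$-$\mathfrak o_D$-lattice functions in $V$, self-dual if $h\neq0$. This is the extended building of $L$, embedded affinely and compatibly with filtrations in that of $\tG$ \cite{BL,BS,Sk0}. A point is \emph{rational} if it comes from a lattice sequence. A point $x$ defines a hereditary order $\fa_x$ in $\End_D(V)$, with radical $\fa_x^1$. Intersecting with $B$ gives a hereditary order $\fb_x$ and its radical $\fb_x^1$. Set
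\[K_x=G\cap(1+\fa_x^1),\qquad L_x=L\cap\fa_x^\times,\qquad L_x^1=L\cap K_x.\]
Then $L_x$ is the stabilizer of $x$. It contains the parahoric subgroup $L_x^\circ$ with index prime to $p$, and $L_x^1$ is the pro-$p$ radical of $L_x^\circ$. We write $e_x$ for the operator of averaging over $L_x^1$.

\begin{lemma}\label{segment}
Let $x,y\in\cB$ and let $w$ lie on the segment $[x,y]$. Then:
\begin{enumerate}
\item $\fa_x\cap\fa_y\subset\fa_w$ and $\fa^1_x\cap\fa^1_y\subset\fa^1_w$;
\item $K_yK_wK_x=K_yK_x$ and $e_ye_we_x=e_ye_x$;
\item $K_yK_x\cap L=L_y^1L_x^1$.
\end{enumerate}
\end{lemma}

\begin{proof}
An apartment containing $x$ and $y$ gives a decomposition $V=\bigoplus_{a\in\mathbb R}V_a$ into $\beta$-stable subspaces, self-dual if $h\ne0$, which splits $x$. The points of $[x,y]$ are obtained by translating each $x\cap V_a$ by $ta$, for $0\le t\le1$. Each block of $\fa_w$ or $\fa_w^1$ is monotone in $t$, which gives (1).

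Let $M$ be the stabilizer of the decomposition in $G$, and $U,\oU$ the two unipotent radicals defined by the order on $\mathbb R$. We have $K_w=(K_w\cap U)(K_w\cap M)(K_w\cap\oU)$, and likewise for $L_w^1$. With a suitable labelling, the first factor increases with $t$, the second is constant and the third decreases. This gives (2), and also
\[K_yK_x=(K_y\cap U)(K_y\cap M)(K_x\cap\oU).\]
The factorization of an element of the big cell of $\tG$ is unique, and is preserved under conjugation by $E^\times$. So if an element commutes with $\beta$, its three factors do too. This gives (3).
\end{proof}

\subsection{Cells}
A \emph{cell} is a class of points of $\cB$ with the same order $\fa_x$, that is, a non-empty intersection of $\cB$ with a facet for $\tG$. We index the objects above by cells, and write $\sigma\le\tau$ if $\fa_\sigma^1\subset\fa_\tau^1$, or equivalently $\fa_\tau\subset\fa_\sigma$. In that case $K_\sigma$ is normal in $K_\tau$, and $L^1_\tau\subset L_\tau\subset L_\sigma$.

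Every cell contains a rational point. A segment meets finitely many cells, and consecutive ones are comparable. The star $\bigcup_{\tau\ge\sigma}\tau$ of $\sigma$ is open. By Lemma \ref{segment}, cells and stars are convex. Each cell $\sigma$ lies above one facet $\bar\sigma$ of the reduced building of $L$, and $L_\sigma^1$ depends only on $\bar\sigma$. For each facet $\ff\ge\bar\sigma$ there is a cell $\tau\ge\sigma$ above $\ff$. If $\ff$ is a chamber, $L^1_\tau$ is a Sylow pro-$p$ subgroup of $L_\sigma$.

\begin{lemma}\label{contractible}
If $Y\subset\cB$ is a non-empty convex union of cells, the poset of cells in $Y$ has contractible nerve.
\end{lemma}

\begin{proof}
Give the poset the topology with basis the sets $\{\tau:\tau\ge\sigma\}$. The map from $Y$ to the poset is continuous, and the preimage of each basic open set is non-empty and convex. By \cite[Theorems 2 and 6]{Mc}, $Y$ is weakly homotopy equivalent to the nerve.
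\end{proof}

\subsection{Depth zero representations}
The direct factor $\Rep(\mathbf 0_L)$ of $\Rep(L)$ has projective generators $\cQ_\sigma=\ind_{L^1_\sigma}^LR_0$. A \emph{coefficient system} is a contravariant functor $\ff\mapsto\Gamma_\ff$ from facets of the reduced building to $R_0$-modules.

\begin{theorem}[Lanard \cite{La}]\label{lanard}
The functor $X\mapsto(X^{L_\ff^1})_\ff$ is an equivalence from $\Rep(\mathbf 0_L)$ to the category of $L$-equivariant coefficient systems $\Gamma$ such that, for all $\ff\le\ff'$, the map $\Gamma_{\ff'}\to\Gamma_\ff$ is an isomorphism onto $\Gamma_\ff^{L^1_{\ff'}}$.
\end{theorem}

This is the main theorem of \cite{La} for the system of idempotents $(e_x)$.

\begin{lemma}\label{HL}
Let $x\ne y$ in $\cB$, and let $x',y'$ be points of the open segment $(x,y)$ sufficiently close to $x,y$ respectively. For any representation $X$ of $L$, the map $e_{y'}:X^{L^1_{x'}}\to X^{L^1_{y'}}$ is bijective.
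\end{lemma}

\begin{proof}
By Lemma \ref{segment}(2), the map is a composite of maps $e_{w^+}:X^{L^1_{w^-}}\to X^{L^1_{w^+}}$, where $w^\pm$ are close to a point $w$ of the segment, on either side of it. The groups $L^1_{w^\pm}/L^1_w$ are unipotent radicals of opposite parabolic subgroups of $\mathsf L=L_w^\circ/L_w^1$. As $p$ is invertible, the theorem of Howlett and Lehrer \cite[Theorem 2.4]{HL} gives $R_0[\mathsf L]e_{w^+}e_{w^-}=R_0[\mathsf L]e_{w^-}$, which proves injectivity. Exchanging $w^\pm$ and applying $g\mapsto g^{-1}$ gives $e_{w^+}e_{w^-}R_0[\mathsf L]=e_{w^+}R_0[\mathsf L]$, which proves surjectivity.
\end{proof}

\section{Heisenberg representations}\label{sec3}

\subsection{Semisimple characters}
For rational $x\in\cB$, let $\theta_x$ be the transfer to $x$ of our semisimple character, defined on $H_x^1$, and let $\eta_x$ be the Heisenberg representation of $J_x^1$. We use the following known facts.

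\begin{enumerate}[label=(H\arabic*)]
\item\label{H1} We have $H^1_x\subset J_x^1\subset K_x$ and $H_x^1\cap L=J_x^1\cap L=L_x^1$. The group $J_x^1$ normalizes $\theta_x$, and $\theta_x([\cdot,\cdot])$ is a symplectic form on the $\FF_p$-space $J^1_x/H_x^1$. The representation $\eta_x$ is monomial of rank $d_x=[J_x^1:H_x^1]^{1/2}$, and $\eta_x\otimes\CC$ is the unique irreducible representation containing $\theta_x$. These data are $L$-equivariant. See \cite[\S4.1]{HKSS}.
\item\label{H2} The elements of $G$ intertwining $\theta_x$ with $\theta_y$ form the set $J_y^1LJ_x^1$; see \cite[Theorem C]{KS}, \cite[Proposition 5.15]{Sk1} and \cite[Theorem 6.12]{Sk2}. The intertwining spaces of $\eta_x$ with itself have rank at most one \cite[Corollary 4.5]{HKSS}.
\item\label{H3} The representations $\ind_{J_x^1}^G\eta_x$ lie in $\Rep(\ft)$ and generate it \cite[Lemma 5.5, Theorem 5.9]{HKSS}.
\end{enumerate}

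A \emph{grading} is a decomposition $V=\bigoplus_{j\in\ZZ}V^{(j)}$ into $\beta$-stable subspaces with $h(V^{(j)},V^{(k)})=0$ for $j+k\ne0$. Let $z\in L$ act on $V^{(j)}$ by $\varpi^j$, where $\varpi$ is a uniformizer of $F_{\mathsf o}$. Its centralizer $M$ is a Levi subgroup of $G$. Let $P=MU$ be the parabolic subgroup whose radical is contracted by $z$, and let $\oU$ be the opposite radical.

Call a rational point $x$ \emph{generic} if it is split by the grading and the projections onto the $V^{(j)}$ are central in $\fb_x/\fb_x^1$. (The grading is then ``properly subordinate''.) Any rational point split by the grading becomes generic after a suitable translation in the direction of $z$. Such a translation does not change the objects attached to $M$.

\begin{enumerate}[resume,label=(H\arabic*)]
\item\label{H4} For generic $x$, the restriction of $\theta_x$ to $H_x^1\cap M$ is a tensor product of semisimple characters of the factors of $M$, with centralizer $L\cap M$. Let $\eta_{x,M}$ be the tensor product of their Heisenberg representations, a representation of $J_x^1\cap M$. It extends to a monomial representation $\eta_{x,P}$ of the group
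\[J_{x,P}=(J_x^1\cap U)(J_x^1\cap M)(H_x^1\cap\oU),\]
trivial on the two outer factors, and $\eta_{x,P}$ induces to $\eta_x$. See \cite[\S4.2]{HKSS}.
\end{enumerate}

\subsection{Intertwining}
The next lemma is \cite[Theorem 4.1]{KS} for classical groups with $D=F$; see also \cite[Proposition 4.3]{Sk3}. We give a proof covering all cases.

\begin{lemma}\label{multone}
For rational $x,y$, the space of $g$-intertwiners from $\eta_x$ to $\eta_y$ has rank one if $g\in J_y^1LJ_x^1$, and is zero otherwise.
\end{lemma}

\begin{proof}
We may work over $\CC$. Since $\theta_x$ induces to $d_x$ copies of $\eta_x$, \ref{H2} shows that the space is non-zero exactly on $J_y^1LJ_x^1$. By equivariance it remains to prove that $n=\dim\Hom_{J_x^1\cap J_y^1}(\eta_x,\eta_y)$ equals $1$.

Suppose $h=0$. Consider $V\oplus V$ with its obvious grading, the element $\beta\oplus\beta$ and the point $x\oplus y$, with $y$ translated to make this point generic. The transfer of $\theta_x$ to $x\oplus y$ restricts to $\theta_x\otimes\theta_y$ on $M$. Let $\omega$ exchange the two copies of $V$. The intersection of $J_{x\oplus y,P}$ with its $\omega$-conjugate has an Iwahori decomposition with Levi part $(J_x^1\cap J_y^1)^2$. So the $\omega$-intertwining space of $\eta_{x\oplus y,P}$ has dimension $n^2$. It is a summand of the $\omega$-intertwining space of $\eta_{x\oplus y}$, so $n=1$ by \ref{H2}.

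In general, put $\Delta=(J_x^1\cap J_y^1)/(H_x^1\cap H_y^1)$. The set $J_y^1J_x^1$ consists of $d_x^2d_y^2/|\Delta|$ double cosets for $(H_y^1,H_x^1)$, all of the same volume. Each of them intertwines $\theta_x$ with $\theta_y$, so their number is also $nd_xd_y$. Hence $n=d_xd_y/|\Delta|$. Now $\Delta$ embeds diagonally in $J_x^1/H_x^1\oplus J_y^1/H_y^1$, and is isotropic for the difference of the two forms. So $n=1$ if and only if $\Delta$ is Lagrangian.

If $h\ne0$, then $p$ is odd, and these spaces are the $\Sigma$-fixed parts of the corresponding spaces for $\tG$. The two eigenspaces of $\Sigma$ are orthogonal, so a $\Sigma$-stable Lagrangian meets each of them in a Lagrangian. The result therefore follows from the case $h=0$.
\end{proof}

For each cell $\sigma$ choose a rational point $x\in\sigma$, and put
\[(\rho_\sigma,W_\sigma)=\ind_{J_x^1}^{K_\sigma}\eta_x,\qquad \cP_\sigma=R_0[G]\otimes_{R_0[K_\sigma]}W_\sigma,\qquad\Gamma_\sigma(\pi)=\Hom_{K_\sigma}(W_\sigma,\pi)\]
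for $\pi\in\Rep(G)$. The functor $\Gamma_\sigma$ is represented by $\cP_\sigma$. Let $f_\sigma\in\Gamma_\sigma(\cP_\sigma)$ be the inclusion of $W_\sigma$. Evaluation at $f_\sigma$ identifies natural transformations $\Gamma_\sigma\to\Gamma_\tau$ with elements of
\[\Gamma_\tau(\cP_\sigma)=\bigoplus_{g\in K_\tau\backslash G/K_\sigma}\cH(\sigma,\tau)_g.\]
Here $\cH(\sigma,\tau)_g$ consists of the maps with image in $R_0[K_\tau gK_\sigma]\otimes W_\sigma$. It is the $g$-intertwining space of $W_\sigma$ and $W_\tau$.

\begin{proposition}\label{hecke}
The map $L_\tau^1\backslash L/L_\sigma^1\to K_\tau\backslash G/K_\sigma$ is injective. The module $\cH(\sigma,\tau)_g$ is free of rank one if $g\in K_\tau LK_\sigma$, and is zero otherwise.
\end{proposition}

\begin{proof}
Injectivity is Lemma \ref{segment}(3) for the cells $g\sigma$ and $\tau$, with $g\in L$. The module $\cH(\sigma,\tau)_g$ is the sum of the intertwining spaces of $\eta_x,\eta_y$ over the $(J_y^1,J_x^1)$-double cosets in $K_\tau gK_\sigma$. By injectivity at most one of these double cosets meets $L$. Apply Lemmas \ref{multone} and \ref{monomial}.
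\end{proof}

Taking $\tau=\sigma$, with possibly different base points, shows that $W_\sigma\otimes\CC$ is irreducible and that $W_\sigma$ does not depend on $x$ up to isomorphism. So $\Gamma_\sigma(\pi)\simeq\Hom_{J_x^1}(\eta_x,\pi)$ for all rational $x\in\sigma$. Taking $\tau=g\sigma$ shows that the conjugate of $W_\sigma$ by $g\in L$ is isomorphic to $W_{g\sigma}$.

Now fix a grading and generic points $x\in\sigma$ and $y\in\tau$, so that $\Gamma_\sigma(\pi)=\Hom_{J_{x,P}}(\eta_{x,P},\pi)$. Let $m\in L\cap M$, and let $\varphi$ be an $m$-intertwiner for $M$: that is, $\varphi\,\eta_{y,M}(j)=\eta_{x,M}(m^{-1}jm)\varphi$ whenever both sides are defined. Define $T_{m,\varphi}:\Gamma_\sigma\to\Gamma_\tau$ by
\[T_{m,\varphi}f=\int_{J_{y,P}}jm\circ f\circ\varphi\,\eta_{y,P}(j)^{-1}\,dj,\]
for the Haar measure of mass one. Let $T^M_{m,\varphi}f$ be the same integral taken over $J_y^1\cap M$, and let $e_U$ denote averaging over $J_y^1\cap U$.

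\begin{lemma}\label{positive}
\begin{enumerate}
\item If $\varphi$ generates the space of $m$-intertwiners for $M$, then $T_{m,\varphi}$ generates $\cH(\sigma,\tau)_m$.
\item If $m^{-1}(J_{y,P}\cap\oU)m\subset J_{x,P}$, then $T_{m,\varphi}f=e_UT^M_{m,\varphi}f$.
\end{enumerate}
\end{lemma}

\begin{proof}
The group $J_{y,P}\cap mJ_{x,P}m^{-1}$ has an Iwahori decomposition, and both representations are trivial on its unipotent parts. So the $m$-intertwiners of $\eta_{x,P},\eta_{y,P}$ are those for $M$. They form a non-zero summand of the rank one module $\cH(\sigma,\tau)_m$, hence all of it. Under this identification $T_{m,\varphi}$ is $\varphi$ times a power of $p$. For (2), factor $j$ along $U$, $M$, $\oU$, and note that $J_{y,P}\cap\oU$ fixes the image of $m\circ f$.
\end{proof}

\subsection{A central extension}
Let $\sigma\le\tau$. By Proposition \ref{hecke}, $\Hom_{K_\sigma}(W_\sigma,W_\tau)$ is free of rank one. A generator $i_{\sigma\tau}$ is a split injection onto the $W_\sigma$-isotypic part. A composite of split injections is split, so $i_{\tau\upsilon}i_{\sigma\tau}=c(\sigma,\tau,\upsilon)i_{\sigma\upsilon}$ for a $2$-cocycle $c$ with values in $R_0^\times$. By Lemma \ref{contractible} we may rescale the $i_{\sigma\tau}$ so that $c=1$. From now on we regard them as inclusions.

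Again by Proposition \ref{hecke}, the stabilizer in $K_\tau$ of the isomorphism class of $W_\sigma$ is $K_\tau\cap K_\sigma LK_\sigma=L_\tau^1K_\sigma$. Clifford theory gives
\begin{equation}\label{clifford}
W_\tau=\bigoplus_{k\in Y_{\sigma\tau}}\rho_\tau(k)W_\sigma,\qquad Y_{\sigma\tau}=K_\tau/L_\tau^1K_\sigma.
\end{equation}

Let $\tL$ be the group of pairs $\tilde g=(g,(\tilde g_\sigma)_\sigma)$, where $g\in L$ and the $\tilde g_\sigma:W_\sigma\to W_{g\sigma}$ are isomorphisms which are compatible with the inclusions and satisfy $\tilde g_\sigma\rho_\sigma(k)=\rho_{g\sigma}(gkg^{-1})\tilde g_\sigma$ for $k\in K_\sigma$. For a given $g$, each $\tilde g_\sigma$ exists and is unique up to a unit. The failure of compatibility is a $1$-cocycle on the poset of cells. So Lemma \ref{contractible} gives a central extension
\[1\to R_0^\times\to\tL\to L\to1.\]

For $l\in L_\sigma^1$, let $s(l)$ be the unique lift which acts on $W_\sigma$ by $\rho_\sigma(l)$. Comparable cells give the same lift, and $\{x:l\in L_x^1\}$ is convex. Hence $s(l)$ does not depend on $\sigma$. The map $s$ is a homomorphism on each $L_\sigma^1$, and $\tilde gs(l)\tilde g^{-1}=s(glg^{-1})$ for all $\tilde g\in\tL$.

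\subsection{Transport along segments}
Let $\pi\in\Rep(G)$. An element $\tilde g$ maps $\Gamma_\sigma(\pi)$ to $\Gamma_{g\sigma}(\pi)$ by $f\mapsto g\circ f\circ\tilde g_\sigma^{-1}$. The group $s(L^1_\sigma)$ acts trivially on $\Gamma_\sigma(\pi)$. By \eqref{clifford} and Frobenius reciprocity, restriction gives isomorphisms
\begin{equation}\label{cartesian}
\Gamma_\tau(\pi)\xrightarrow{\ \sim\ }\Gamma_\sigma(\pi)^{s(L_\tau^1)}\qquad(\sigma\le\tau).
\end{equation}
So we have an inclusion $\Gamma_\tau\to\Gamma_\sigma$, and a projection $\Gamma_\sigma\to\Gamma_\tau$ given by averaging over $s(L_\tau^1)$. For $x\in\sigma$ and $y\in\tau$, with $\sigma,\tau$ now arbitrary, let $t_{y,x}:\Gamma_\sigma\to\Gamma_\tau$ be the composite of these maps along the cells met by $[x,y]$.

\begin{lemma}\label{support}
For $x\in\sigma$, $y\in\tau$ and $\tilde g\in\tL$, we have $t_{y,gx}\circ\tilde g\in\cH(\sigma,\tau)_g$.
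\end{lemma}

\begin{proof}
The image of $\tilde gf_\sigma$ is $g\otimes W_\sigma$. On passing to the next cell $\upsilon$, the new image lies in the span of the $K_\upsilon$-translates of the old one. By Lemma \ref{segment}(2), the product of the successive groups $K_\upsilon$ is $K_yK_{gx}$.
\end{proof}

For a facet $\ff$, let $\Gamma_\ff$ be the limit of the $\Gamma_\sigma$ over the cells above $\ff$. The maps between these are isomorphisms by \eqref{cartesian}, and the union of these cells is convex. So $\Gamma_\ff\to\Gamma_\sigma$ is an isomorphism for each such $\sigma$, by Lemma \ref{contractible}.

For $\ff\le\ff'$, choose cells $\sigma\le\tau$ above them to obtain a map $\Gamma_{\ff'}\to\Gamma_\ff$. For fixed $\sigma$ the possible $\tau$ have convex union, so the map does not depend on $\tau$. It is unchanged if $\sigma$ is replaced by $\sigma'\ge\sigma$ above $\ff$, as one sees by taking $\tau\ge\sigma'$. So it does not depend on $\sigma$ either. Choosing chains $\sigma\le\tau\le\upsilon$ shows that these maps are transitive. Thus $(\Gamma_\ff(\pi))_\ff$ is an $\tL$-equivariant coefficient system.

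\section{Beta extensions}\label{sec4}

In this section we show that $s$ extends to a splitting of $\tL$.

\subsection{A quadratic character}
If $p=2$, put $\epsilon_\sigma=1$. Suppose $p$ is odd. The algebra $\fa_\sigma/\fa_\sigma^1$ is a product of matrix algebras over finite fields. Let $\operatorname{tr}$ be the sum of the matrix traces, each followed by the field trace to $\FF_p$. The symmetric form $\operatorname{tr}(XY)$ is non-degenerate, and is invariant under all automorphisms and anti-automorphisms.

Let $\mathsf g_\sigma$ be the whole algebra if $h=0$, and the subspace of skew elements if $h\ne0$. It is a non-degenerate quadratic space over $\FF_p$, on which $L_\sigma$ acts by conjugation. Define $\mathsf l_\sigma$ in the same way from $\fb_\sigma/\fb_\sigma^1$, using the trace of that algebra. Writing $\sn$ for the spinor norm, we define a character of $L_\sigma$ by the Legendre symbol
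\[\epsilon_\sigma(g)=\left(\frac{\sn(g\mid\mathsf g_\sigma)\,\sn(g\mid\mathsf l_\sigma)}{p}\right).\]
We write $\sgn(g\mid Y)$ for the signature of the permutation of a finite set $Y$ induced by conjugation by $g$.

\begin{lemma}\label{sign}
If $p$ is odd, $\sigma\le\tau$ and $g\in L_\tau$, then $\epsilon_\sigma(g)=\epsilon_\tau(g)\sgn(g\mid Y_{\sigma\tau})$.
\end{lemma}

\begin{proof}
In $\fa_\sigma/\fa_\sigma^1$, the subalgebra $\fa_\tau/\fa_\sigma^1$ is block upper triangular, with nilradical $\fa_\tau^1/\fa_\sigma^1$. So $\mathsf n=\mathsf g_\sigma\cap(\fa_\tau^1/\fa_\sigma^1)$ is totally isotropic, and $\mathsf n^\perp/\mathsf n=\mathsf g_\tau$ as quadratic spaces. The stabilizer of $\mathsf n$ in the orthogonal group is an extension of $\GL(\mathsf n)\times\mathrm O(\mathsf g_\tau)$ by a $p$-group, and the spinor norm on $\GL(\mathsf n)$ is the determinant. Hence, modulo squares,
\[\sn(g\mid\mathsf g_\sigma)=\det(g\mid\mathsf n)\,\sn(g\mid\mathsf g_\tau).\]
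By the Zolotarev--Frobenius lemma, the Legendre symbol of $\det(g\mid\mathsf n)$ is $\sgn(g\mid\mathsf n)$. The map $X\mapsto1+X$ if $h=0$, or the Cayley map if $h\ne0$, is an $L_\tau$-equivariant bijection $\mathsf n\to K_\tau/K_\sigma$. The same argument applies to $\mathsf l_\sigma$. Therefore
\[\epsilon_\sigma(g)=\epsilon_\tau(g)\sgn(g\mid K_\tau/K_\sigma)\sgn(g\mid L_\tau^1/L_\sigma^1).\]

A choice of coset representatives identifies $K_\tau/K_\sigma$ with $Y_{\sigma\tau}\times L_\tau^1/L_\sigma^1$. Then $g$ acts by $(k,l)\mapsto(g\cdot k,\,l_k\,glg^{-1})$ for certain $l_k\in L_\tau^1$. Both factors have odd cardinality, and translations in a group of odd order are even. So $\sgn(g\mid K_\tau/K_\sigma)=\sgn(g\mid Y_{\sigma\tau})\sgn(g\mid L_\tau^1/L_\sigma^1)$.
\end{proof}

\subsection{Splittings over stabilizers}

\begin{proposition}\label{local}
For each cell $\sigma$ there is a unique splitting $s_\sigma:L_\sigma\to\tL$ such that
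\begin{enumerate}[(a)]
\item $s_\sigma=s$ on $L_\tau^1$ for all $\tau\ge\sigma$;
\item $\det(s_\sigma(g)\mid W_\sigma)\in\epsilon_\sigma(g)\mu$ for all $g\in L_\sigma$.
\end{enumerate}
If $\sigma\le\tau$, then $s_\sigma$ restricts to $s_\tau$ on $L_\tau$.
\end{proposition}

\begin{proof}
Let $d$ be the rank of $W_\sigma$. Choose $\upsilon\ge\sigma$ such that $S=L_\upsilon^1$ is a Sylow pro-$p$ subgroup of $L_\sigma$, and let $n=[L_\sigma:S]$. Two splittings as in the statement differ by a character trivial on $S$, hence of order prime to $p$, whose $d$-th power has values in $\mu$. Such a character is trivial, which proves uniqueness.

Let $\tL_\sigma$ be the preimage of $L_\sigma$. The preimage of $S$ is $R_0^\times\times s(S)$. Let $\nu:\tL_\sigma\to R_0^\times$ be the transfer of the projection of this subgroup to $R_0^\times$. On $R_0^\times$ it is the $n$-th power map. For $l\in S$, the usual formula writes $\nu(s(l))$ as a product of projections of elements
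\[\tilde g^{-1}s(l)^k\tilde g=s(g^{-1}l^kg),\qquad\text{with }g^{-1}l^kg\in S.\]
So $\nu$ is trivial on $s(S)$. Next, $s(S)$ acts on $W_\sigma\subset W_\upsilon$ through a finite $p$-group. So for large $b$ the character $\nu'=\det(\,\cdot\mid W_\sigma)^{p^b}$ is trivial on $s(S)$, and it is the $dp^b$-th power map on $R_0^\times$.

As $n$ is prime to $dp^b$, some product of powers of $\nu$ and $\nu'$ is the identity on $R_0^\times$. Its kernel gives a splitting which agrees with $s$ on $S$. It satisfies (a), since each $L^1_\tau$ is conjugate in $L_\sigma$ to a subgroup of $S$. Its determinant is a smooth character of a compact group, so has values in $\pm\mu$. If $p=2$, then (b) holds. If $p$ is odd then so is $d$, and we achieve (b) by twisting by a quadratic character, which does not affect (a).

Finally let $g\in L_\tau$, and consider the action of $s_\sigma(g)$ on $W_\tau$. It permutes the summands of \eqref{clifford} as $g$ permutes $Y_{\sigma\tau}$. Identify each summand with $W_\sigma$ using a coset representative. Each non-zero block is then $s_\sigma(g)|_{W_\sigma}$ followed by an element of the pro-$p$ group $L_\tau^1K_\sigma$. Hence, modulo $\mu$,
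\[\det(s_\sigma(g)\mid W_\tau)\equiv\sgn(g\mid Y_{\sigma\tau})^d\,\epsilon_\sigma(g)^{|Y_{\sigma\tau}|}\equiv\epsilon_\tau(g),\]
by Lemma \ref{sign} if $p$ is odd, and because $-1\in\mu$ if $p=2$. By uniqueness, $s_\sigma$ restricts to $s_\tau$.
\end{proof}

The fixed points in $\cB$ of an element of $L$ form a convex union of cells. So the $s_\sigma$ combine to a single map on $\bigcup_\sigma L_\sigma$, which we again call $s$. By uniqueness it commutes with conjugation by $\tL$.

\subsection{Splitting the extension}
Let $M$ be the smallest Levi subgroup of $G$ containing $L$, denoted $M_c(\beta)$ in \cite[\S3.1]{HKSS}. We have
\[M=M_0\times M_1\times\dots\times M_r,\qquad L=L_0\times L_1\times\dots\times L_r.\]
Here $M_0$ is classical or trivial, and $L_0$ has compact centre. For $j\ge1$, $M_j$ is a general linear group over $D$, and $L_j$ is the centralizer in $M_j$ of a field. (A split $\mathrm{SO}_2$ factor of $L$ counts among the $L_j$ with $j\geq1$.) Choose the grading which defines $M$ and for which $M_j=\GL_D(V^{(j)})$.

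Fix a chamber $C$ of the reduced building of $L$, with Iwahori subgroup $I$ and stabilizer $\mathbf I$. Let $x\in\cB$ be a generic point above the barycentre of $C$, lying in a cell $\sigma$. For $j\ge1$, the group $\mathbf I\cap L_j$ is the semidirect product of $I\cap L_j$ and an infinite cyclic group $\langle\Pi_j\rangle$. The element $\Pi_j$ acts on the $j$-th component of $x$ by a translation. Putting $m_a=\prod_j\Pi_j^{a_j}$ for $a\in\ZZ^r$, we have
\[\mathbf I=L_x\rtimes\{m_a:a\in\ZZ^r\}.\]

\begin{lemma}\label{commute}
Lifts $\tilde m_a\in\tL$ of the elements $m_a$ commute with one another.
\end{lemma}

\begin{proof}
The commutator $c(a,a')=[\tilde m_a,\tilde m_{a'}]\in R_0^\times$ is bimultiplicative. Call $a$ \emph{positive} if
\[m_a(J_{x,P}\cap U)m_a^{-1}\subset J_{x,P}\quad\text{and}\quad m_a^{-1}(J_{x,P}\cap\oU)m_a\subset J_{x,P}.\]
Since $z\in\mathbf I$, there is $b$ with $m_b\in zL_x$. For any $a$, the vector $a+nb$ is positive for large $n$. So the positive vectors generate $\ZZ^r$, and we may assume that $a,a'$ are positive.

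The element $\Pi_j$ normalizes the $j$-th tensor factor of $\eta_{x,M}$. Choose an invertible intertwiner $\varphi_j$ on that factor, and put $\varphi_a=1\otimes\bigotimes_j\varphi_j^{a_j}$. By Lemma \ref{positive}(2), $T_a=T_{m_a,\varphi_a}$ is given by $T_af=e_Um_a\circ f\circ\varphi_a$. Positivity gives $e_Um_ae_U=e_Um_a$. Hence $T_aT_{a'}=T_{a+a'}=T_{a'}T_a$.

On the other hand, the preimage of $\mathbf I$ acts on the functor $\Gamma_C\simeq\Gamma_\sigma$, and $\tilde m_a$ acts as $t_{x,m_ax}\circ\tilde m_a$. By Lemmas \ref{support} and \ref{positive}(1), this is a non-zero multiple of $T_a$. So $\tilde m_a$ and $\tilde m_{a'}$ commute on $\Gamma_\sigma(\cP_\sigma)$. This module is free and non-zero, so $c(a,a')=1$.
\end{proof}

\begin{theorem}\label{split}
The map $s$ extends to a splitting $L\to\tL$, which is unique up to an unramified character.
\end{theorem}

\begin{proof}
Let $L^{\mathrm{aff}}$ be the normal subgroup generated by the parahoric subgroups. It acts on the reduced building with the closure of $C$ as a strict fundamental domain, and with parahoric subgroups as stabilizers \cite[Chapter 7]{KP}. As the building is simply connected, $L^{\mathrm{aff}}$ is the amalgam of the parahoric subgroups of the faces of $C$ \cite[II.12.21]{BH}. So the restrictions of $s$ to these extend to a splitting over $L^{\mathrm{aff}}$. Since $s$ commutes with conjugation, this splitting agrees with $s$ on every parahoric subgroup. It therefore commutes with conjugation by $\tL$.

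Choose lifts of $\Pi_1,\dots,\Pi_r$. They commute by Lemma \ref{commute}, and they normalize $s(L_x)$. So $s|_{L_x}$ extends to a splitting over $\mathbf I$. We have $L=L^{\mathrm{aff}}\mathbf I$ and $L^{\mathrm{aff}}\cap\mathbf I=I$, and the two splittings agree on $I$. They therefore combine to a splitting over $L$.

If $y$ lies above the closure of $C$, then $L_y=L_y^\circ(L_y\cap\mathbf I)$, and the compact group $L_y\cap\mathbf I$ lies in $L_x$. So the splitting agrees with $s$ on $L_y$, and by conjugation on every stabilizer. Two such splittings differ by a character which is trivial on all compact subgroups.
\end{proof}

\section{Reduction to depth zero}\label{sec5}

\subsection{The equivalence}
Fix a splitting as in Theorem \ref{split}. For $\pi\in\Rep(G)$, the coefficient system $(\Gamma_\ff(\pi))$ is now $L$-equivariant, and it satisfies the condition of Theorem \ref{lanard} by \eqref{cartesian}. We obtain an $R_0$-linear functor $\cF:\Rep(G)\to\Rep(\mathbf 0_L)$, with identifications
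\begin{equation}\label{invariants}
\cF(\pi)^{L_\sigma^1}=\Gamma_\sigma(\pi)
\end{equation}
compatible with the inclusions and with the action of $L$. By \eqref{invariants}, $\cF$ is exact, commutes with direct sums, and kills the factors of $\Rep(G)$ other than $\Rep(\ft)$. By Lemma \ref{segment}(2), the map $t_{y,x}$ becomes $e_y$.

\begin{proposition}\label{generator}
For $g\in L$ and $y\in\tau$, the natural transformation $e_yg:\Gamma_\sigma\to\Gamma_\tau$ generates $\cH(\sigma,\tau)_g$.
\end{proposition}

\begin{proof}
It lies in $\cH(\sigma,\tau)_g$ by Lemma \ref{support}. Replacing $\sigma$ by $g\sigma$, we may assume $g=1$. The case $\sigma=\tau$ is clear, so take $x\in\sigma\neq\tau$.

If $e_yf_\sigma$ is not a generator, it is divisible by an element of some maximal ideal $\mathfrak m$ of $R_0$. Let $\pi=\cP_\sigma/\mathfrak m\cP_\sigma$, and let $\bar f\in\Gamma_\sigma(\pi)$ be the image of $f_\sigma$. Then $e_y\bar f=0$ in $\cF(\pi)$. Take $x',y'$ as in Lemma \ref{HL}. Since $L_y^1\subset L_{y'}^1$, Lemma \ref{segment}(2) gives $e_{y'}e_{x'}\bar f=e_y\bar f=0$. Hence $e_{x'}\bar f=0$ by Lemma \ref{HL}.

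But $e_{x'}\bar f$ is the average of the maps $l\circ\bar f\circ s(l)^{-1}$, for $l\in L_{x'}^1/L_x^1$. These are non-zero, and their images lie in the distinct summands $l\otimes W_\sigma/\mathfrak mW_\sigma$ of $\pi$. This is a contradiction.
\end{proof}

\begin{theorem}\label{equiv}
For every $R_0$-algebra $R$, the functor $\cF$ induces an $R$-linear equivalence $\Rep_R(\ft)\simeq\Rep_R(\mathbf 0_L)$.
\end{theorem}

\begin{proof}
Let $v_\sigma$ be the canonical generator of $\cQ_\sigma$, and let $\iota_\sigma:\cQ_\sigma\to\cF(\cP_\sigma)$ send $v_\sigma$ to $f_\sigma$. For $y\in\tau$, the elements $e_ygv_\sigma$ with $g\in L_\tau^1\backslash L/L_\sigma^1$ form a basis of $\cQ_\sigma^{L_\tau^1}$. Their images $e_ygf_\sigma$ form a basis of $\Gamma_\tau(\cP_\sigma)$, by Propositions \ref{hecke} and \ref{generator}. So $\iota_\sigma$ is bijective on $L_\tau^1$-invariants for all $\tau$. As both sides have depth zero, it is an isomorphism. The composite
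\[\Hom_G(\cP_\tau,\cP_\sigma)\xrightarrow{\ \cF\ }\Hom_L(\cF(\cP_\tau),\cF(\cP_\sigma))\xrightarrow[\sim]{\ \iota_\tau^*\ }\cF(\cP_\sigma)^{L_\tau^1}=\Gamma_\tau(\cP_\sigma)\]
is Frobenius reciprocity, so the first map is bijective.

By \ref{H3}, the $\cP_\sigma$ are finitely generated projective generators of $\Rep(\ft)$. We have shown that $\cF$ is fully faithful on them, and takes them to the finitely generated projective generators $\cQ_\sigma$ of $\Rep(\mathbf 0_L)$. Being exact and compatible with direct sums, $\cF$ is an equivalence when $R=R_0$.

In general, an object of $\Rep_R(\ft)$ is an object $\pi$ of $\Rep(\ft)$ together with an $R_0$-algebra map $R\to\End_G(\pi)$, and similarly in depth zero. An $R_0$-linear equivalence transports this structure.
\end{proof}

\begin{remark}\label{levi}
A Levi subgroup $M$ of $G$ is a product of groups of the kind we consider. The tensor product of the equivariant systems $(W_\sigma)$ of its factors gives a functor $\cF_M$. Proposition \ref{generator} and Theorem \ref{equiv} hold for $\cF_M$, with the same proofs.
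\end{remark}

\subsection{Application 1: Blocks}
An equivalence of categories identifies centres and hence primitive central idempotents. Theorem \ref{equiv} and the decomposition by endo-parameter therefore give:

\begin{corollary}
The categories $\Rep_R(\ft)$ and $\Rep_R(\mathbf 0_{G_\beta})$ have isomorphic centres, and $\cF$ induces a bijection between their $R$-blocks. Every $R$-block of $G$ is equivalent to a depth zero $R$-block of some $G_\beta$.
\end{corollary}

\subsection{Application 2: Hecke algebras and full intertwining}
Let $x\in\sigma$ be rational. The $\eta_x$-isotypic part of $W_\sigma$ is one copy of $\eta_x$, and it is stable under $s(L_x)$. As $s$ agrees with $\rho_\sigma$ on $L_x\cap J_x^1=L_x^1$, we obtain an extension $\kappa_x$ of $\eta_x$ to $J_x=L_xJ_x^1$, defined over $R_0$.

\begin{corollary}\label{kappa}
Let $x,y$ be rational points.
\begin{enumerate}
\item For every $R$-representation $\zeta$ of $L_x/L_x^1$, we have $\cF(\ind_{J_x}^G(\kappa_x\otimes\zeta))\simeq\ind_{L_x}^L\zeta$. If $\zeta'$ is an $R$-representation of $L_y/L_y^1$, the resulting isomorphism
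\[\Hom_G\bigl(\ind_{J_y}^G(\kappa_y\otimes\zeta'),\ind_{J_x}^G(\kappa_x\otimes\zeta)\bigr)\simeq\Hom_L\bigl(\ind_{L_y}^L\zeta',\ind_{L_x}^L\zeta\bigr)\]
matches the parts supported on $J_ygJ_x$ and $L_ygL_x$, for each $g\in L$.
\item Every element of $G_\beta$ intertwines $\kappa_x$ with $\kappa_y$. If $x$ is a vertex, $\kappa_x$ is a beta extension.
\end{enumerate}
\end{corollary}

\begin{proof}
By \eqref{invariants}, $\cF(\pi)^{L_x^1}=\Hom_{J_x^1}(\kappa_x,\pi)$ as representations of $L_x$. So
\[\Hom_G(\ind_{J_x}^G(\kappa_x\otimes\zeta),\pi)=\Hom_{L_x}(\zeta,\cF(\pi))=\Hom_L(\ind_{L_x}^L\zeta,\cF(\pi)).\]
Yoneda's lemma gives the first isomorphism, naturally in $\zeta$. For $\zeta=R_0[L_x/L_x^1]$ it is the inverse of $\iota_\sigma$. On $L_y^1$-invariants, $\iota_\sigma$ matches the parts supported on $L_y^1gL_x^1$ and $J_y^1gJ_x^1$, by Propositions \ref{hecke} and \ref{generator}. The general statement on supports follows by writing $\zeta$ as a quotient of a free $R_0[L_x/L_x^1]$-module, and then applying $\Hom_{L_y}(\zeta',-)$.

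For trivial $\zeta$ and $\zeta'$, every double coset $L_ygL_x$ supports a non-zero map, which gives the intertwining in (2). Let $x$ be a vertex, and let $y$ be a rational point close to $x$ and above a chamber. By \eqref{clifford}, the restriction of $\kappa_x$ to the Sylow pro-$p$ subgroup $L_y^1J_x^1$ of $J_x$ induces to the same irreducible representation of $K_y$ as $\eta_y$ does. This is the condition defining beta extensions; see \cite[Proposition 3.7, Theorem 4.1]{St} and \cite[\S6.1]{HKSS}.
\end{proof}

\section{Parabolic induction and restriction}\label{sec6}

Fix any grading, with parabolic subgroup $P=MU$. Then $Q=L\cap P$ is a parabolic subgroup of $L$, with Levi factor $L'=L\cap M$, and every parabolic subgroup of $L$ arises in this way. The points of $\cB$ split by the grading form the extended building $\cB'$ of $L'$. The characters $\theta_x|_M$, for generic $x$, are intertwined by $L'$, so they are transfers of one another. They define an endo-parameter $\ft_M$ for $M$, and Remark \ref{levi} gives a functor $\cF_M:\Rep(M)\to\Rep(\mathbf 0_{L'})$. We write $i_P,r_P$ for non-normalized parabolic induction and restriction.

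\begin{theorem}\label{parabolic}
There is a depth zero character $\chi:L'\to R_0^\times$ such that, for every $R_0$-algebra $R$,
\[\cF_M\circ r_P\simeq\chi\otimes(r_Q\circ\cF)\ \text{ on }\Rep_R(\ft),\qquad\cF\circ i_P\simeq i_Q\circ(\chi^{-1}\otimes\cF_M)\ \text{ on }\Rep_R(\ft_M).\]
\end{theorem}

\begin{proof}
The functors $r_Q$ and $i_Q$ preserve depth zero, and $i_P$ takes $\Rep_R(\ft_M)$ to $\Rep_R(\ft)$ by \cite[Theorem 5.9]{HKSS}. So the second isomorphism follows from the first by taking right adjoints. It suffices to prove the first for $R=R_0$, and we may assume that the grading is non-trivial.

For $\pi\in\Rep(\ft)$, put $X_1=\cF_M(r_P\pi)$ and $X_2=r_Q\cF(\pi)$. For $x\in\cB'$, write $X_i^x$ for the invariants under $L_x^1\cap M$, and $e_x'$ for averaging over this group. For generic $x$, the projections to the two Jacquet modules give natural maps
\[q_{1,x}:\cF(\pi)^{L_x^1}=\Hom_{J_{x,P}}(\eta_{x,P},\pi)\to\Hom_{J_x^1\cap M}(\eta_{x,M},r_P\pi)=X_1^x,\qquad q_{2,x}:\cF(\pi)^{L_x^1}\to X_2^x.\]
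Let $x,y$ be generic, and let $m\in L'$ satisfy the condition of Lemma \ref{positive}(2). Then
\begin{equation}\label{qm}
q_{i,y}\circ e_ym\ \sim\ e_y'm\circ q_{i,x}\qquad(i=1,2),
\end{equation}
where $\sim$ denotes equality up to a unit independent of $\pi$. For $i=1$ this follows from Lemma \ref{positive} and from Proposition \ref{generator} for $G$ and for $M$. For $i=2$ it follows directly from the Iwahori decomposition of $L_y^1$.

We claim that the $q_{i,x}$ are bijective. For large $n$, the operator $T_n=T_{z^n,1}$ is given by $T_nf=e_Uz^nf$, and $T_n\sim e_xz^n$. Since $x$ is generic, small translations of $x$ in the direction of $z^{\pm1}$ do not change $L_x^1$. So $T_n$ is invertible, by Lemma \ref{HL} for the segment $[z^nx,x]$. If $q_{1,x}f=0$, then averaging over $z^{-n}(J_x^1\cap U)z^n$ kills $f$ for large $n$. Hence $T_nf=0$, and $f=0$.

Conversely, lift $\psi\in X_1^x$ to a $(J_x^1\cap M)$-map $f_0:\eta_{x,M}\to\pi$. For large $n$, the group $J_{x,P}\cap\oU$ fixes the image of $z^nf_0$. Then $f=e_Uz^nf_0$ is $J_{x,P}$-equivariant and $q_{1,x}f=z^n\psi$. So $q_{1,x}(T_n^{-1}f)=\psi$. The same argument, applied to the trivial representation of $L_x^1$, treats $q_{2,x}$. This proves the claim.

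Put $\Phi_x=q_{1,x}q_{2,x}^{-1}:X_2^x\to X_1^x$. For any $m\in L'$ and large $n$, we may apply \eqref{qm} to $z^nm$, and also to $z^n$ with $x=y$. As $z$ is central in $L'$, we deduce
\begin{equation}\label{Phi}
\Phi_y\circ e_y'm\ \sim\ e_y'm\circ\Phi_x\qquad\text{for all }m\in L'.
\end{equation}

Choose a generic point in each cell $\sigma$ of $\cB'$, the cells now being taken relative to $M$, and write $\Phi_\sigma$ for the corresponding map. The units occurring below are unique: for $\pi=\ind_{J_x^1}^G\eta_x$, the modules $X_i^x$ are free and non-zero. For $\sigma\le\tau$, \eqref{Phi} with $m=1$ says that $\Phi_\sigma$ restricts to $c(\sigma,\tau)\Phi_\tau$ for a unit $c(\sigma,\tau)$. These units form a $1$-cocycle. By Lemma \ref{contractible} we may rescale the $\Phi_\sigma$ so that they commute with the inclusions.

For $g\in L'$, \eqref{Phi} now gives $g\,\Phi_\sigma=\chi(g,\sigma)\,\Phi_{g\sigma}\,g$ for a unit $\chi(g,\sigma)$. This unit is the same for comparable cells, hence is independent of $\sigma$. It is therefore a character $\chi$ of $L'$, and it is trivial on each $L_x^1\cap M$. So the $\Phi_\sigma$ form an isomorphism between the equivariant coefficient systems of $\chi\otimes X_2$ and $X_1$, natural in $\pi$. We conclude by Theorem \ref{lanard}.
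\end{proof}

\begin{thebibliography}{99}
\bibitem{AFMO} J.~Adler, J.~Fintzen, M.~Mishra and K.~Ohara, \emph{Reduction to depth zero for tame $p$-adic groups via Hecke algebra isomorphisms}, arXiv:2408.07805.
\bibitem{Be} J.~Bernstein, \emph{Le ``centre'' de Bernstein}, in Repr\'esentations des groupes r\'eductifs sur un corps local, Hermann, 1984.
\bibitem{Bl} C.~Blondel, \emph{Repr\'esentation de Weil et $\beta$-extensions}, Ann. Inst. Fourier 62 (2012).
\bibitem{BH} M.~Bridson and A.~Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.
\bibitem{BL} P.~Broussous and B.~Lemaire, \emph{Building of $\GL(m,D)$ and centralizers}, Transform. Groups 7 (2002).
\bibitem{BS} P.~Broussous and S.~Stevens, \emph{Buildings of classical groups and centralizers of Lie algebra elements}, J. Lie Theory 19 (2009).
\bibitem{BK} C.~Bushnell and P.~Kutzko, \emph{Smooth representations of reductive $p$-adic groups: structure theory via types}, Proc. London Math. Soc. 77 (1998).
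\bibitem{Ch} G.~Chinello, \emph{Blocks of the category of smooth $\ell$-modular representations of $\GL(n,F)$ and its inner forms: reduction to level $0$}, Algebra Number Theory 12 (2018).
\bibitem{DatF} J.-F.~Dat, \emph{A functoriality property for blocks of $p$-adic linear groups}, Contemp. Math. 691 (2017).
\bibitem{DatE} J.-F.~Dat, \emph{Equivalences of tame blocks for $p$-adic linear groups}, Math. Ann. 371 (2018).
\bibitem{DF} J.-F.~Dat and J.~Fintzen, \emph{Parametrization and reduction to depth zero of $\overline{\ZZ}[\frac1p]$-blocks of tame $p$-adic groups}, arXiv:2602.12333.
\bibitem{FKS} J.~Fintzen, T.~Kaletha and L.~Spice, \emph{A twisted Yu construction, Harish-Chandra characters, and endoscopy}, Duke Math. J. 172 (2023).
\bibitem{He} V.~Heiermann, \emph{Local Langlands correspondence for classical groups and affine Hecke algebras}, Math. Z. 287 (2017).
\bibitem{HKSS} D.~Helm, R.~Kurinczuk, D.~Skodlerack and S.~Stevens, \emph{Block decompositions for $p$-adic classical groups and their inner forms}, arXiv:2405.13713, revised version.
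\bibitem{HKSS2} D.~Helm, R.~Kurinczuk, D.~Skodlerack and S.~Stevens, \emph{Cuspidal endo-support and strong beta extensions}, arXiv:2604.01781.
\bibitem{HL} R.~Howlett and G.~Lehrer, \emph{On Harish-Chandra induction and restriction for modules of Levi subgroups}, J. Algebra 165 (1994).
\bibitem{KP} T.~Kaletha and G.~Prasad, \emph{Bruhat--Tits theory: a new approach}, Cambridge University Press, 2023.
\bibitem{KS} R.~Kurinczuk and S.~Stevens, \emph{Cuspidal $\ell$-modular representations of $p$-adic classical groups}, J. reine angew. Math. 764 (2020).
\bibitem{La} T.~Lanard, \emph{Equivalence of categories between coefficient systems and systems of idempotents}, Represent. Theory 25 (2021).
\bibitem{Mc} M.~McCord, \emph{Singular homology groups and homotopy groups of finite topological spaces}, Duke Math. J. 33 (1966).
\bibitem{Sk0} D.~Skodlerack, \emph{The centralizer of a classical group and Bruhat--Tits buildings}, Ann. Inst. Fourier 63 (2013).
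\bibitem{Sk1} D.~Skodlerack, \emph{Semisimple characters for inner forms I: $\GL_m(D)$}, arXiv:1703.04904.
\bibitem{Sk2} D.~Skodlerack, \emph{Semisimple characters for inner forms II: Quaternionic forms of $p$-adic classical groups ($p$ odd)}, arXiv:1801.00265.
\bibitem{Sk3} D.~Skodlerack, \emph{Cuspidal irreducible complex or $l$-modular representations of quaternionic forms of $p$-adic classical groups for odd $p$}, arXiv:1907.02922.
\bibitem{SY} D.~Skodlerack and S.~Ye, \emph{Semisimple types for quaternionic forms of $p$-adic classical groups and compatible beta-extensions}, arXiv:2607.01074.
\bibitem{St} S.~Stevens, \emph{The supercuspidal representations of $p$-adic classical groups}, Invent. Math. 172 (2008).
\end{thebibliography}

\end{document}
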